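\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{Multiplicity sequence and monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Multiplicity sequence, L\^e numbers, integral dependence, monodromy, Milnor fibration, Bernstein--Sato polynomial}

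\begin{abstract}
Let $f$ be a holomorphic function germ with arbitrary critical locus, and let $\delta$ be the degree of the minimal polynomial of the monodromy on its nearby cycles. We prove that $f^{\delta-1}$ is integral over the $\delta$-th power of the Jacobian ideal. We deduce a sharp B\'ezout inequality for the multiplicity sequence of this ideal, so that an embedded topological type admits only finitely many sequences of L\^e numbers. We also show that only finitely many Milnor fibrations occur for a given $\delta$ and a given number of variables, and we bound the multiplicity sequence of an arbitrary ideal by the degree of its Bernstein--Sato polynomial.
\end{abstract}

\maketitle

\section{Introduction}

We show that the topology of a complex hypersurface singularity forces an equation of integral dependence, and that this equation bounds the multiplicity sequence of the Jacobian ideal. No assumption is made on the singular locus.

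Let $R=\C\{z_1,\dots,z_n\}$, with maximal ideal $\m$, and let $J(f)$ be the Jacobian ideal of $0\neq f\in\m$. For an isolated singularity the Milnor number is the Hilbert--Samuel multiplicity of $J(f)$, and Teissier \cite{T} used Rees' theorem \cite{R} to derive equisingularity from the constancy of such multiplicities. For non-isolated singularities the Milnor number is replaced by Massey's L\^e numbers \cite{M1}. By \cite{GG,AR}, the generic L\^e numbers form the multiplicity sequence $c_0,\dots,c_n$ of $J(f)$. Gaffney and Gassler \cite{GG} in the analytic case, and Polini, Trung, Ulrich and Validashti \cite{PTUV} in general, proved that the multiplicity sequence detects integral dependence and obeys a principle of specialization. See \cite{CC} for a recent proof.

These results lead from numbers to geometry. Much less is known about the way back. The Milnor number of an isolated singularity is a topological invariant, but Teissier's sequence $\mu^*$ is not \cite{BS}, and neither are the L\^e numbers \cite{FG}. Zariski asked whether the multiplicity is one \cite{Z}. It is constant in $\mu$-constant families \cite{FP}, but counterexamples to the general statement were announced in 2026 (see the discussion in \cite{Sam}). Massey's inequalities bound the Betti numbers of the Milnor fiber by the L\^e numbers, and give nothing in the other direction. This leaves the following question.

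\begin{question}\label{Q}
Does the embedded topological type of a reduced hypersurface singularity determine the multiplicity sequence of its Jacobian ideal up to finitely many possibilities?
\end{question}

For the multiplicity of the hypersurface alone, a crude bound follows from known facts. The log canonical threshold is at most $n/e(R/(f))$, and its exponential is an eigenvalue of the monodromy at some nearby point \cite{Ko}. That argument says nothing about the L\^e numbers, and we know of no earlier topological bound for them in the non-isolated case.

We answer Question~\ref{Q} affirmatively. Let $\delta=\delta(f)$ be the degree of the minimal polynomial of the monodromy acting on the complex of nearby cycles near the origin. This integer is defined topologically. It is at most $n$ times the number of eigenvalues of the local monodromies, and at most the degree of the Bernstein--Sato polynomial $b_f$. Our key result, Theorem~\ref{key}, is the relation
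\[
f^{\delta-1}\in\overline{J(f)^{\delta}}.
\]
Its consequences say that $f$ behaves like a polynomial of degree $\delta$. First, if $f$ is singular, then
\[
e(R/(f))\le\delta\qquad\text{and}\qquad \sum_{i=1}^n\frac{c_i(J(f))}{(\delta-1)^i}\le 1
\]
(Theorem~\ref{jac}). Both inequalities are equalities for singular monomials and generic determinants. Second, the Milnor fibration of $f$ can be read from its Taylor polynomial of degree $\delta$. Hence only finitely many Milnor fibrations occur for given $n$ and $\delta$ (Corollary~\ref{finite}), although a non-isolated singularity is not finitely determined. Third, the method applies to an arbitrary proper ideal $I\ne0$ generated by polynomials and gives
\[
\sum_{i=1}^n \frac{c_i(I)}{(\deg b_I)^i}\le 1
\]
(Theorem~\ref{ideal}). We finish by characterizing Morse--Bott functions by their monodromy, and by deriving Fern\'andez de Bobadilla's conjecture on one-dimensional critical loci from an argument of Schnell and Yang.

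The idea of the proof is that the Hodge filtration on nearby cycles gives a chain of ideals on which the Jacobian ideal acts stably, while the logarithm of the monodromy acts as multiplication by $f$. For isolated singularities the second fact goes back to Varchenko \cite{V}.

\section{Preliminaries}

We collect what we need about the multiplicity sequence and about nearby cycles, and we establish the basic properties of $\delta$.

The multiplicity sequence $c_0(I),\dots,c_n(I)$ was defined by Achilles and Manaresi \cite{AM}. As in \cite{PTUV}, we index it by codimension. Let $I$ be a nonzero proper ideal of $R$, so that $c_0(I)=0$, and let $x_1,\dots,x_n$ be general elements of $I$. Put
\[
P_0=R,\qquad P_i=R/\big((x_1,\dots,x_i):I^\infty\big).
\]
The element $x_i$ is a nonzerodivisor on $P_{i-1}$. The ring $P_i$ is zero or equidimensional of dimension $n-i$, and $P_n=0$. The numbers $m_i(I)=e(P_i)$, with $e(0)=0$, are the \emph{polar multiplicities} of $I$.

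The length formula \cite[4.1]{AM}, \cite[2.1]{PTUV} says that $c_i(I)$ is the sum of the numbers $\lambda((P_{i-1}/x_iP_{i-1})_\p)\,e(R/\p)$ over the primes $\p\supset I$ of height $i$. At a prime not containing $I$, the rings $P_{i-1}/x_iP_{i-1}$ and $P_i$ agree. The associativity formula therefore gives
\begin{equation}\label{polar}
e(P_{i-1}/x_iP_{i-1})=c_i(I)+m_i(I)\qquad\text{for }1\le i\le n.
\end{equation}
We also use the following statements, which are \cite[2.4, 3.1 and 4.2]{PTUV}.

\begin{proposition}\label{quoted}
Let $I$ be a nonzero proper ideal of $R$.
\begin{enumerate}[$(a)$]
\item If $h=\hgt I$, then $c_h(I)=\sum e(I,R_\p)\,e(R/\p)$, where $\p$ runs over the primes of height $h$ containing $I$.
\item If $x,\underline y$ is a system of parameters of a Noetherian local ring $P$ and $x$ is a nonzerodivisor, then $e((\underline y),P/(x))\le e((x),P/(\underline y))$.
\item An ideal containing $I$ is integral over $I$ if and only if it has the same multiplicity sequence.
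\end{enumerate}
\end{proposition}

Now let $0\ne f\in\m$ be defined on a small ball $X$ about the origin. Write $\psi_f$ and $\varphi_f$ for the nearby and vanishing cycles of the constant sheaf $\C_X$, shifted so that they are perverse sheaves on $V(f)$, and write $T$ for the monodromy. The stalks of $\psi_f$ and $\varphi_f$ at $p$ are the cohomology and the reduced cohomology of the Milnor fiber at $p$. We define
\[
\delta(f)=\text{the degree of the minimal polynomial of }T\in\operatorname{End}(\psi_f).
\]
This degree cannot increase when $X$ shrinks, and we take its stable value.

To compute with $\psi_f$ we use the $\DD$-module $B=\bigoplus_{k\ge0}\OO_X\partial_t^k$ of the graph of $f$, on which
\begin{equation}\label{action}
\partial_i(g\partial_t^k)=(\partial_ig)\partial_t^k-(\partial_if)g\,\partial_t^{k+1},\qquad
t(g\partial_t^k)=fg\,\partial_t^k-kg\,\partial_t^{k-1}.
\end{equation}
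Let $F_kB=\bigoplus_{j\le k}\OO_X\partial_t^j$. Parts (a) and (b) of the next theorem are due to Kashiwara and Malgrange \cite{Ka,Mal}, and part (c) is due to Saito \cite{S1,S2}.

\begin{theorem}\label{Vfil}
Near the origin, $B$ has an exhaustive, decreasing, left continuous filtration by coherent $\DD_X\langle t,\partial_tt\rangle$-submodules $V^\alpha$, $\alpha\in\mathbb Q$, with a discrete set of jumps. Write $\Gr^\alpha=V^\alpha/V^{>\alpha}$.
\begin{enumerate}[$(a)$]
\item One has $1\in V^{>0}$ and $\partial_tV^\alpha\subset V^{\alpha-1}$. Moreover $tV^\alpha\subset V^{\alpha+1}$, with equality for $\alpha>0$.
\item The operator $\partial_tt-\alpha$ is nilpotent on $\Gr^\alpha$. Under the Riemann--Hilbert correspondence, $\bigoplus_{0<\alpha\le1}\Gr^\alpha$ corresponds to $\psi_f$, $\bigoplus_{0\le\alpha<1}\Gr^\alpha$ corresponds to $\varphi_f$, and $\exp(-2\pi i\,\partial_tt)$ corresponds to $T$.
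\item For $0\le\alpha\le 1$ the filtration induced by $F$ on $\Gr^\alpha$ is good. Up to a shift it is the Hodge filtration of the mixed Hodge modules $\psi_f$ and $\varphi_f$.
\end{enumerate}
\end{theorem}

Let $r_\alpha$ be the least integer $r\ge0$ such that $(\partial_tt-\alpha)^r$ kills $\Gr^\alpha$ near the origin. By (b),
\begin{equation}\label{delta}
\delta(f)=\sum_{0<\alpha\le1}r_\alpha .
\end{equation}

\begin{proposition}\label{basic}
\begin{enumerate}[$(a)$]
\item If the monodromies of the Milnor fibers at the points of $V(f)$ near $0$ have $k$ eigenvalues altogether, then $\delta(f)\le nk$.
\item $\delta(f)\le\deg b_f$, where $b_f$ is the Bernstein--Sato polynomial of $f$ at $0$.
\item The minimal polynomial of $T$ on $\varphi_f$ has degree $\delta(f)-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
A generalized eigenspace of $\psi_f$ vanishes if all its stalks do, and $r_\alpha\le n$ by the monodromy theorem for nearby cycles \cite{S1}. This gives (a).

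For (b) let $N=\DD_X\langle t,\partial_tt\rangle\cdot1$, so that $b_f(-\partial_tt)N\subset tN$. Fix $0<\alpha\le1$. By coherence $V^{\alpha+j}=t^jV^\alpha\subset N$ for some $j$. Thus $\Gr^{\alpha+j}\cong\Gr^\alpha$ is a subquotient of $N/t^lN$ for large $l$, and it is killed by $\prod_{i<l}b_f(-\partial_tt+i)$. Hence $r_\alpha$ is at most the number of roots of $b_f$ congruent to $-\alpha$ modulo $\Z$, counted with multiplicity. Now use \eqref{delta}.

The perverse sheaf $\C_X[n]$ has no nonzero subobject or quotient supported on $V(f)$. So in the standard factorization $\psi_f\to\varphi_f\to\psi_f$ of $T-1$, the first map is surjective and the second is injective. Since $1$ is an eigenvalue of $T$ on $\psi_f$, this proves (c).
\end{proof}

Two reduced germs $f,g$ have the same \emph{embedded topological type} if some germ of a homeomorphism of $(\C^n,0)$ takes $V(f)$ onto $V(g)$.

\begin{proposition}\label{top}
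Let $f$ be reduced with $s$ irreducible factors. On the reduced germs with the embedded topological type of $f$, the function $\delta$ takes at most $2^{s-1}$ values. In particular, $\delta$ is a topological invariant of irreducible germs.
\end{proposition}

\begin{proof}
Let $U=X\setminus V(f)$, and let $[f]\in H^1(U;\Z)$ be the class of $f\colon U\to\C^*$. Up to a shift, $\psi_f$ is the restriction to $V(f)$ of the derived direct image of the constant sheaf from the infinite cyclic cover of $U$ defined by $[f]$, and $T$ is induced by the deck transformation. Suppose that a homeomorphism $h$ takes $V(f)$ to $V(g)$ and that $h^*[g]=\pm[f]$. Then $h$ identifies $(\psi_g,T)$ with $(\psi_f,T^{\pm1})$, so $\delta(g)=\delta(f)$.

In general, $h$ permutes the irreducible components \cite[Lemma A.8]{GL}. The first cohomology of the complement of an irreducible germ $V(f_i)$ is $\Z[f_i]$. Therefore $h^*[g]=\sum_{i=1}^s\varepsilon_i[f_i]$ with $\varepsilon_i=\pm1$. By the first paragraph, two germs that yield the same vector $(\varepsilon_i)$ up to sign have the same $\delta$.
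\end{proof}

\section{The key technical result}

In this section we turn the minimal polynomial of the monodromy into an equation of integral dependence. We work with stalks at the origin. For $k\ge0$ and $\alpha\in\mathbb Q$ consider the ideal of leading coefficients
\[
I_{k,\alpha}=\{g\in R\mid g\partial_t^k\in V^\alpha+F_{k-1}B\},
\]
and define $I_{k,>\alpha}$ in the same way from $V^{>\alpha}$. Then
\begin{equation}\label{graded}
\Gr^F_k\Gr^\alpha\cong I_{k,\alpha}/I_{k,>\alpha}.
\end{equation}
Up to indexing, these are the higher multiplier ideals of Schnell and Yang \cite{SY}.

\begin{lemma}\label{ideals}
Write $J=J(f)$, and let $0<\alpha\le1$.
\begin{enumerate}[$(a)$]
\item $JI_{k,\alpha}\subset I_{k+1,\alpha}$, and $I_{k+1,\alpha}=JI_{k,\alpha}+I_{k+1,>\alpha}$ for $k\gg0$.
\item $f^{r_\alpha}I_{k,\alpha}\subset I_{k+r_\alpha,>\alpha}$.
\item $I_{k,>1}=fI_{k,>0}$, and $I_{k,>0}\ne0$.
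\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{action}, the operator $\partial_i$ maps $F_kB$ to $F_{k+1}B$ and multiplies the leading coefficient by $-\partial_if$. It preserves $V^\alpha$, which gives the inclusion in (a). Since $F$ is good on $\Gr^\alpha$, for $k\gg0$ we have
\[
F_{k+1}\Gr^\alpha=F_k\Gr^\alpha+\sum_i\partial_iF_k\Gr^\alpha .
\]
Taking coefficients of $\partial_t^{k+1}$ gives the equality in (a).

The operator $\partial_tt-\alpha$ maps $F_kB$ to $F_{k+1}B$ and multiplies the leading coefficient by $f$. Its $r_\alpha$-th power maps $V^\alpha$ into $V^{>\alpha}$. This proves (b).

We have $V^{>1}=tV^{>0}$. Since $R$ is a domain, $t$ preserves the degree in $\partial_t$, and it multiplies the leading coefficient by $f$. Hence $I_{k,>1}=fI_{k,>0}$. Finally $(\partial_tt)^k\cdot1\in V^{>0}$, so $f^k\in I_{k,>0}$.
\end{proof}

\begin{theorem}[\bf Integral Dependence from Monodromy]\label{key}
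Let $0\ne f\in\m$ and $\delta=\delta(f)$. Then $f^{\delta-1}$ is integral over $J(f)^\delta$. Equivalently, there is a constant $C$ such that near the origin
\[
|f|^{\delta-1}\le C\,\|df\|^{\delta}.
\]
\end{theorem}

\begin{proof}
Write $J=J(f)$ and $L_k=I_{k,>0}$. Let $0<\alpha_1<\dots<\alpha_l=1$ include all jumps of $V$ in $(0,1]$. By left continuity and Lemma~\ref{ideals}(c), for each $k$ we have a chain
\[
L_k=I_{k,\alpha_1}\supset I_{k,\alpha_2}\supset\dots\supset I_{k,\alpha_l}\supset I_{k,>1}=fL_k,
\]
in which $I_{k,>\alpha_j}=I_{k,\alpha_{j+1}}$ for $j<l$.

Applying Lemma~\ref{ideals}(a) at each step of the chain, we find for $k\gg0$
\[
JL_k\subset L_{k+1}\subset JL_k+fL_{k+1}.
\]
By Nakayama's Lemma, $L_{k+1}=JL_k$ for $k\gg0$.

Applying Lemma~\ref{ideals}(b) at each step instead, and using \eqref{delta}, we find $f^\delta L_k\subset fL_{k+\delta}$. After cancelling $f$, we obtain for $k\gg0$
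\[
f^{\delta-1}L_k\subset L_{k+\delta}=J^\delta L_k .
\]
The ideal $L_k$ is a finitely generated faithful $R$-module, so the determinant trick shows that $f^{\delta-1}$ is integral over $J^\delta$. The equivalence with the inequality is the analytic criterion for integral dependence \cite{LT}.
\end{proof}

\begin{remark}
Thus the exponent in \L ojasiewicz's gradient inequality is at most $1-1/\delta(f)$, and hence at most $1-1/\deg b_f$. The case $\delta=1$ is A'Campo's theorem that a singular germ has nonzero vanishing cycles \cite{AC}. Related counts of jumps occur in \cite{ELSV}, where jumping numbers bound Artin--Rees numbers, and in \cite{JKSY}, where the $V$-filtration bounds the least power of $f$ that lies in $J(f)$.
\end{remark}

\section{Bounds for the multiplicity sequence}

We first show that the multiplicity sequence of an ideal $I$ is controlled by those Rees valuations of $\m I$ that are centered at $\m$. We then estimate these valuations by Theorem~\ref{key}.

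Let $I=(f_1,\dots,f_r)$ be a nonzero proper ideal of $R$. Let $Y\to X$ be the normalized blowup of $\m I$. It is the normalization of the closure in $X\times\PP^{n-1}\times\PP^{r-1}$ of the graph of $([z],[f_1:\dots:f_r])$. The fiber $Z$ over the origin is a projective variety of pure dimension $n-1$, and it is finite over $\PP^{n-1}\times\PP^{r-1}$. Each irreducible component $E$ of $Z$ defines a valuation $v_E$. At a general point of $E$ the space $Y$ is smooth, $E$ is defined by a coordinate $u$, and
\begin{equation}\label{local}
\m\OO_Y=(u^p),\qquad I\OO_Y=(u^q),\qquad\text{where } p=v_E(\m),\ q=v_E(I).
\end{equation}
We write $\Omega^1(\log E)$ for the module generated by $du/u$ and the holomorphic $1$-forms.

\begin{lemma}\label{bezout}
Suppose that $v_E(I)\le D\,v_E(\m)$ for every component $E$ of $Z$. Then
\[
\sum_{i=1}^n \frac{c_i(I)}{D^i}\le1\qquad\text{and}\qquad m_i(I)\le D^i\ \text{ for all } i.
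\]
\end{lemma}

\begin{proof}
Write $c_i=c_i(I)$ and $m_i=m_i(I)$. It suffices to prove
\begin{equation}\label{step}
c_i+m_i\le D\,m_{i-1}\qquad\text{for }1\le i\le n.
\end{equation}
Indeed, $m_0=1$ and $m_n=0$, so dividing by $D^i$ and summing gives the first claim. The second follows by induction.

If $P_{i-1}=0$, both sides of \eqref{step} vanish, so assume that $P=P_{i-1}\ne0$. The points of $Z$ at which the description \eqref{local} fails lie in a closed subset $Z'$ of dimension at most $n-2$. The invertible sheaves $I\OO_Y$ and $\m\OO_Y$ are generated by the $f_j$ and by the $z_j$. We choose the general elements $x_1,\dots,x_i$ of $I$, and then general linear forms $\underline y=y_1,\dots,y_{n-i}$. Viewing them as sections of these two sheaves, we may arrange that
\begin{itemize}
\item the $n-1$ sections $x_1,\dots,x_{i-1},\underline y$ have no common zero on $Z'$;
\item the $n$ sections $x_1,\dots,x_i,\underline y$ have no common zero on $Z$;
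\item $\underline y$ is a superficial sequence for $\m$ on $P$, and $x_i,\underline y$ is a system of parameters of $P$.
\end{itemize}
The ring $A=P/(\underline y)$ then has dimension one, and $e(A)=m_{i-1}$. By \eqref{polar} and Proposition~\ref{quoted}(b),
\[
c_i+m_i=e(P/x_iP)\le e((\underline y),P/x_iP)\le e((x_i),A).
\]

Let $\gamma$ be a branch of the curve defined by $A$. It is not contained in $V(I)$, because $x_i$ is a parameter of $A$. So $\gamma$ lifts to $Y$, and the lift meets $Z$ at a common zero of the sections $x_1,\dots,x_{i-1},\underline y$. At this point \eqref{local} holds for some $E$, and $x_i$ generates $I\OO_Y$. Therefore
\[
\ord_\gamma(x_i)=q\ord_\gamma(u)\le Dp\ord_\gamma(u)=D\ord_\gamma(\m).
\]
Summing over the branches with their multiplicities gives $e((x_i),A)\le D\,e(A)$. This proves \eqref{step}.
\end{proof}

\begin{theorem}[\bf B\'ezout Inequality]\label{jac}
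Let $0\ne f\in\m^2$ and $\delta=\delta(f)$. Then $2\le e(R/(f))\le\delta$,
\[
\sum_{i=1}^n\frac{c_i(J(f))}{(\delta-1)^i}\le1,\qquad\text{and}\qquad m_i(J(f))\le(\delta-1)^i\ \text{ for all } i.
\]
\end{theorem}

\begin{proof}
Put $J=J(f)$ and $e=e(R/(f))=\ord f$. Since $\ord J=e-1$, Theorem~\ref{key} gives $(\delta-1)e\ge\delta(e-1)$, that is, $e\le\delta$.

Take $I=J$ in the construction above, with the partial derivatives as generators, and let $E$ be a component of $Z$. We claim that $v_E(f)\le p+q$. Near a general point of $E$ write $z=u^p\zeta$ and $(\partial_1f,\dots,\partial_nf)=u^qa$, where the vectors $\zeta$ and $a$ vanish nowhere. Then
\[
df=u^{p+q}\Big(p\,(a\cdot\zeta)\frac{du}{u}+a\cdot d\zeta\Big).
\]
If $v_E(f)>p+q$, then $df\in u^{p+q+1}\Omega^1(\log E)$. Taking the residue along $E$ gives $a\cdot\zeta=0$ on $E$, and restricting to $E$ then gives $a\cdot d\zeta=0$ on $E$. Consider the map
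\[
(s,s',w)\longmapsto(s\,\zeta(w),\,s'a(w))\in\C^n\times\C^n,\qquad s,s'\in\C^*,\ w\in E.
\]
It pulls the canonical $1$-form of $\C^n\times\C^n=T^*\C^n$ back to zero. It has generic rank $n+1$, because $E$ is finite over $\PP^{n-1}\times\PP^{n-1}$. This is impossible, since an isotropic submanifold of $T^*\C^n$ has dimension at most $n$. The claim follows.

Theorem~\ref{key} now gives
\[
\delta q\le(\delta-1)v_E(f)\le(\delta-1)(p+q),
\]
so $q\le(\delta-1)p$. Apply Lemma~\ref{bezout} with $D=\delta-1$.
\end{proof}

The claim in this proof is a valuative form of Teissier's formula for the intersection of $V(f)$ with a polar curve \cite{T}. We can now answer Question~\ref{Q}.

\begin{corollary}\label{answer}
Let $f\in\m^2$ be reduced. As $g\in\m^2$ ranges over the reduced germs with the embedded topological type of $f$, the multiplicity sequence of $J(g)$, the polar multiplicities of $J(g)$, and the multiplicities of $V(g)$ and of its singular locus take only finitely many values. If $f$ is irreducible, then $c_i(J(g))\le(\delta(f)-1)^i$ for all such $g$ and all $i$.
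\end{corollary}

\begin{proof}
Combine Theorem~\ref{jac} with Proposition~\ref{top}. The multiplicity of the singular locus is at most $c_h(J(g))$, where $h=\hgt J(g)$, by Proposition~\ref{quoted}(a).
\end{proof}

\begin{example}
Let $f$ be a form of degree $d\ge2$ with $\deg b_f=d$, for instance a monomial or the determinant of a generic $d\times d$ matrix. Theorem~\ref{jac} and Proposition~\ref{basic}(b) give $\delta(f)=d=e(R/(f))$. The ideal $J(f)$ is generated by forms of degree $d-1$, so \eqref{step} is an equality with $D=d-1$. Hence the B\'ezout inequality is an equality as well.

For the determinant, the Milnor fiber at the origin is $\mathrm{SL}_d(\C)$, and its monodromy is homotopic to the identity. So $\delta$ cannot be replaced by the degree of the minimal polynomial on the cohomology of that one fiber.
\end{example}

We turn to arbitrary ideals. Budur, Musta\c t\u a and Saito attached a Bernstein--Sato polynomial $b_I$ to every nonzero ideal $I=(f_1,\dots,f_r)$ of $\C[z_1,\dots,z_n]$ \cite{BMS}. Musta\c t\u a proved that the global Bernstein--Sato polynomial of $\sum_jy_jf_j$ is $(s+1)b_I(s)$ \cite{Mu}.

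\begin{theorem}[\bf Arbitrary Ideals]\label{ideal}
Let $I=(f_1,\dots,f_r)$ be a nonzero proper ideal of $R$, let $g=\sum_jy_jf_j\in\C\{z,y\}$, and let $D=\delta(g)-1$. Then
\[
\sum_{i=1}^n\frac{c_i(I)}{D^i}\le1.
\]
If the $f_j$ are polynomials, then $D\le\deg b_I$.
\end{theorem}

\begin{proof}
The last statement follows from Proposition~\ref{basic}(b) and Musta\c t\u a's theorem. By Lemma~\ref{bezout} it remains to show that $q\le Dp$ for each component $E$ of $Z$.

Work near a general point of $E$. After renumbering, $z_1$ generates $\m\OO_Y$ and $f_1$ generates $I\OO_Y$. Put $\zeta_i=z_i/z_1$ and $a_j=f_j/f_1$ for $i,j\ge2$. The finite map $E\to\PP^{n-1}\times\PP^{r-1}$ is an immersion at our point. Hence $dz_1/z_1$, the $d\zeta_i$ and the $da_j$ generate $\Omega^1(\log E)$, and we can write
\[
\frac{df_1}{f_1}=\beta_1\frac{dz_1}{z_1}+\sum_{i\ge2}\beta_i\,d\zeta_i+\sum_{j\ge2}\gamma_j\,da_j
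\]
with $\beta_i,\gamma_j\in\OO_Y$. Set $\eta_1=1+\sum_{j\ge2}\gamma_ja_j$ and $\eta_j=-\gamma_j$ for $j\ge2$. Then $\sum_j\eta_jf_j=f_1$. Using $f_1da_j=df_j-a_jdf_1$ and $z_1d\zeta_i=dz_i-\zeta_idz_1$, we obtain
\[
\sum_j\eta_j\,df_j=\frac{f_1}{z_1}\Big(\beta_1\,dz_1+\sum_{i\ge2}\beta_i(dz_i-\zeta_i\,dz_1)\Big).
\]
The $dz_i$ are independent on a dense open subset of $Y$, so $z_1\sum_j\eta_j\,\partial_if_j\in f_1\OO_Y$ for every $i$.

Consider the map germ $(z,z_1\eta)$ from $Y$ to $(\C^{n+r},0)$. It pulls $g$ back to $z_1f_1$, and it pulls every partial derivative of $g$ back into $f_1\OO_Y$. Theorem~\ref{key} for $g$ therefore yields $D(p+q)\ge(D+1)q$, that is, $q\le Dp$.
\end{proof}

Equality holds for $I=(z_1^d)$. The case $D=1$ gives a smoothness criterion, whose converse is in \cite{BMS}.

\begin{corollary}
If the Bernstein--Sato polynomial of a nonzero ideal $I\subset\C[z_1,\dots,z_n]$ has degree one, then the scheme $V(I)$ is smooth.
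\end{corollary}

\begin{proof}
Move a given point of $V(I)$ to the origin and extend $I$ to $R$. Theorem~\ref{ideal} gives $\sum_ic_i(I)\le1$. By Proposition~\ref{quoted}(a), there is a prime $\p\supset I$ of height $h=\hgt I$ with $e(R/\p)=1$. Moreover $c_h(I)=1$, and all other $c_i(I)$ vanish. Now $R/\p$ is regular, so $\p$ is generated by part of a coordinate system and has the same multiplicity sequence as $I$. By Proposition~\ref{quoted}(c), $I$ is a reduction of $\p$. An ideal generated by a regular sequence has no proper reduction, so $I=\p$.
\end{proof}

\section{Monodromy and the Milnor fibration}

In this section we show that a bound on $\delta$ leaves only finitely many Milnor fibrations, and we describe two situations in which the vanishing cycles force the critical locus to be smooth.

For a holomorphic function $P$ and $\rho,\eta>0$, let $M(P,\rho,\eta)$ be the set $\{\|z\|\le\rho,\ |P(z)|=\eta\}$, together with the map $P$ to the circle of radius $\eta$. Let $z^\perp$ be the complex hyperplane orthogonal to $z$. Call the triple $(P,\rho,\eta)$ \emph{regular} if $dP\ne0$ on $M(P,\rho,\eta)$ and $dP|_{z^\perp}\ne0$ at those of its points where $\|z\|=\rho$. By Ehresmann's theorem, $M(P,\rho,\eta)$ is then a smooth fiber bundle, and its isomorphism class is constant in a connected smooth family of regular triples. The Milnor fibration of $f$ is $M(f,\varepsilon,\eta)$ for $0<\eta\ll\varepsilon\ll1$.

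The next theorem is an analogue of the Kuiper--Kuo theorem \cite{Kuo} for non-isolated singularities.

\begin{theorem}[\bf Finite Determinacy]\label{det}
Let $0\neq f\in\m$, let $d\ge\delta(f)$, and let $P$ be the Taylor polynomial of degree $d$ of $f$. For all small $\rho>0$ and $\eta=\rho^{d+1/2}$, the triple $(P,\rho,\eta)$ is regular and $M(P,\rho,\eta)$ is isomorphic to the Milnor fibration of $f$.
\end{theorem}

\begin{proof}
By Theorem~\ref{key}, near the origin we have
\begin{equation}\label{loj}
|f|^{d-1}\le C\|df\|^d .
\end{equation}
We claim that there are $c,\varepsilon>0$ such that
\begin{equation}\label{sphere}
\|df|_{z^\perp}\|\ge c\,\|df\|\quad\text{on}\quad\Omega=\{\|z\|\le\varepsilon,\ 0<|f(z)|\le2\|z\|^{d+1/2}\}.
\end{equation}
Otherwise the curve selection lemma gives a real analytic arc $z(u)$ with $z(0)=0$ that lies in $\Omega$ for $u>0$ and along which $\|df|_{z^\perp}\|=o(\|df\|)$. Since $z'(u)$ is asymptotically parallel to $z(u)$, the derivative of $f(z(u))$ has the same order as $\|df\|\,\|z'\|$. Hence $|f|$ has the same order as $\|df\|\,\|z\|$ along the arc. Then \eqref{loj} shows that $|f|/\|z\|^d$ is bounded away from zero, which contradicts the definition of $\Omega$. This proves the claim.

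Shrink $\varepsilon$ so that it is a Milnor radius for $f$, and let $\rho\ll\varepsilon$. For $\rho\le r\le\varepsilon$ the triple $(f,r,\eta)$ is regular, by \eqref{loj} and \eqref{sphere}. So $M(f,\rho,\eta)$ is the Milnor fibration.

Now put $f_\tau=f+\tau(P-f)$ for $0\le\tau\le1$, and let $z\in M(f_\tau,\rho,\eta)$. Since $|P-f|=O(\rho^{d+1})=o(\eta)$, we have $\eta/2\le|f(z)|\le2\eta$. By \eqref{loj}, $\|df\|$ is at least a positive constant times
\[
\eta^{1-1/d}=\rho^{\,d-1/2-1/(2d)},
\]
whereas $\|d(P-f)\|=O(\rho^d)$. Thus $\|df_\tau-df\|=o(\|df\|)$, uniformly in $z$ and $\tau$. In particular $df_\tau\ne0$. If $\|z\|=\rho$, then $z\in\Omega$, and \eqref{sphere} gives $df_\tau|_{z^\perp}\ne0$. So every triple $(f_\tau,\rho,\eta)$ is regular, and the theorem follows.
\end{proof}

\begin{corollary}\label{finite}
Fix $n$ and $d$. The germs $f$ in $n$ variables with $\delta(f)\le d$ have only finitely many Milnor fibrations, up to isomorphism of smooth bundles. The same holds for the germs whose local monodromies near the origin have at most $d$ eigenvalues altogether, and for the germs with $\deg b_f\le d$.
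\end{corollary}

\begin{proof}
The regular triples $(P,\rho,\eta)$ with $\deg P\le d$ form an open semialgebraic subset of a real vector space of finite dimension. It has finitely many connected components, and each component yields one bundle. Apply Theorem~\ref{det}, and then Proposition~\ref{basic}.
\end{proof}

The smallest value of $\delta$ for a singular germ is $2$, and in that case the germ is determined.

\begin{proposition}\label{MB}
Let $0\ne f\in\m^2$. The monodromy acts on $\varphi_f$ as a scalar near the origin if and only if $f=z_1^2+\dots+z_c^2$ in suitable coordinates.
\end{proposition}

\begin{proof}
For a sum of squares, $\varphi_f$ is a shifted constant sheaf of rank one on a smooth germ, so $T$ is a scalar. Conversely, if $T$ is a scalar, then $\delta(f)=2$ by Proposition~\ref{basic}(c), and $f\in\overline{J(f)^2}$ by Theorem~\ref{key}. By the splitting lemma we may write
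\[
f=z_1^2+\dots+z_c^2+g(z_{c+1},\dots,z_n),\qquad g\in\m^3.
\]
Reducing modulo $z_1,\dots,z_c$ gives $g\in\overline{J(g)^2}$. If $g\ne0$, then $\ord g\ge2(\ord g-1)$, which is impossible for $\ord g\ge3$.
\end{proof}

Fern\'andez de Bobadilla conjectured that an irreducible one-dimensional critical locus is smooth if the cohomology of the Milnor fiber is constant along it \cite{F}; see also \cite{M2}. The ideals of Section~3 give a short proof. The mechanism is the one by which Schnell and Yang show that centers of minimal exponent are normal \cite{SY}, and we claim only the application.

\begin{proposition}\label{bob}
Suppose that the critical locus $\Sigma$ of $f$ is an irreducible curve germ and that the cohomology sheaves of $\varphi_f$ are constant on $\Sigma$. Then $\Sigma$ is smooth.
\end{proposition}

\begin{proof}
At a general point of $\Sigma$ the transversal singularity is isolated. Hence $\varphi_f$ is a nonzero sum of copies of $\C_\Sigma[1]$. This perverse sheaf is simple, since $\Sigma$ is irreducible.

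Choose $(k,\alpha)$ lexicographically smallest such that $0\le\alpha<1$ and $\Gr^F_k\Gr^\alpha\ne0$ at the origin. We have $I_{0,0}=R$, because $1\in V^0$. If $j<k$ and $I_{j,0}=R$, then $I_{j,1}=R$ by \eqref{graded}, and so $I_{j+1,0}=R$ because $\partial_tV^1\subset V^0$. Thus $I_{k,0}=R$, and by minimality $I_{k,\alpha}=R$. Therefore $F_{k-1}\Gr^\alpha=0$, and $F_k\Gr^\alpha\cong R/I_{k,>\alpha}$ is a nonzero cyclic $R$-module.

Let $W$ be the weight filtration, and let $w$ be the largest integer such that $N=F_k\Gr^W_w\Gr^\alpha$ is nonzero. Then $N$ is a quotient of $F_k\Gr^\alpha$, so it is cyclic. On the other hand, $N$ is a direct summand of the lowest Hodge piece of a polarizable pure Hodge module with strict support $\Sigma$. Such a Hodge module is the direct image of one on the normalization of $\Sigma$, and its lowest Hodge piece is a free module over the local ring $\C\{u\}$ of the normalization \cite{S2,S3}. An $R$-linear direct summand of this module is again a free $\C\{u\}$-module, because $\C\{u\}$ and $\OO_{\Sigma,0}$ have the same quotient field. Hence $\C\{u\}$ is a cyclic $R$-module, and $\Sigma$ is smooth.
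\end{proof}

Our results bound the numerical invariants within a topological type. They do not show that the multiplicity is constant in a topologically trivial family of non-isolated singularities. A natural first step in that direction is the following problem, which Proposition~\ref{MB} settles when the transversal Milnor number is one.

\begin{problem}
Suppose that the cohomology sheaves of $\varphi_f$ are constant on the critical locus of $f$, whose dimension is now arbitrary. Is the critical locus smooth?
\end{problem}

\end{document}
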